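\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\G}{\Gamma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Lc}{\mathcal L}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Recurrence, cogrowth and Poincar\'e series]{Recurrence of covers, cogrowth and Poincar\'e series for subgroups of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20F67; Secondary 37D35, 37D40, 60J10}
\keywords{Poincar\'e series, Cannon coding, recurrence, cogrowth}

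\begin{document}

\begin{abstract}
We show that the Poincar\'e series of any subgroup of a hyperbolic group, near the critical exponent of the ambient group, is uniformly comparable to the Green function of its Schreier graph. This holds for word metrics, for strongly hyperbolic metrics and for the lengths attached to flip-invariant Gibbs measures. It follows that the geodesic flow on any cover of a closed manifold of variable negative curvature is ergodic for the Liouville measure, or for the lifted Bowen--Margulis measure, exactly when Brownian motion on the cover is recurrent. We also show that the drop in the critical exponent is comparable to the spectral gap, and we find the order of growth of normal subgroups with virtually nilpotent quotient.
\end{abstract}

\maketitle

\section{Introduction}

Let $M=K\backslash\mathbb H^n$ be a complete hyperbolic manifold and fix $p\in\mathbb H^n$. By the theorem of Hopf, Tsuji and Sullivan \cite{Sul79}, the following are equivalent:
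\begin{enumerate}
\item the geodesic flow on $T^1M$ is ergodic for the Liouville measure;
\item the Poincar\'e series $\sum_{g\in K}e^{-td(p,gp)}$ diverges at $t=n-1$;
\item Brownian motion on $M$ is recurrent.
\end{enumerate}
The third condition is the one that can be checked in practice. For a cover of a closed manifold it depends only on the Schreier graph of the cover. Its link with the other two is a feature of constant curvature: the Green function of $\mathbb H^n$ decays like $e^{-(n-1)d}$. A similar computation expresses the bottom of the spectrum of $M$ in terms of the critical exponent of $K$ \cite{Sul87}. For free groups with free generators, the counterpart is the cogrowth formula of Grigorchuk and Cohen \cite{Gri,Coh}.

There are no such formulae in variable curvature, or for a general word metric on a hyperbolic group. The equivalence of (1) and (2) survives for every Gibbs measure, once the series is suitably weighted \cite{PPS}. Kaimanovich \cite{Kai} proved the equivalence of (1) and (3) with the harmonic measure in place of the Liouville measure, but these two are in general mutually singular. Abelian covers can be treated by Fourier analysis \cite{Rees,PS}, and for group extensions of shifts recurrence is known to force amenability \cite{Jae}. This leaves a basic question. On an arbitrary cover of a closed negatively curved manifold, is ergodicity for the Liouville or Bowen--Margulis measure equivalent to recurrence? More generally, how much of the cogrowth formula remains true for subgroups of a hyperbolic group? To our knowledge the first question has been open. We answer it positively, and we show that the formula holds up to constants near the critical exponent.

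Let $\G$ be a non-elementary hyperbolic group. We work with a class of functions $\psi:\G\to\R$ that we call \emph{H\"older lengths} (Definition \ref{def.length}). It contains all word lengths, the displacement functions of strongly hyperbolic metrics quasi-isometric to a word metric, and the lengths defined by flip-invariant Gibbs measures. For a subgroup $K\le\G$ set
\[
\eta_K(t)=\sum_{g\in K}e^{-t\psi(g)},\qquad v_K=\inf\{t\ge0:\eta_K(t)<\infty\},\qquad v=v_\G .
\]
Fix a finite symmetric generating set, and let $p_n(K)$ be the probability that simple random walk on $\G$ lies in $K$ at time $n$. This is the return probability on the Schreier graph $K\backslash\G$. Put
\[
G_K(s)=\sum_{n\ge0}(1+s)^{-n}p_n(K),\qquad \rho_K=\limsup_{n\to\infty}p_n(K)^{1/n}.
\]

\begin{theorem}\label{thm.1}
Let $\psi$ be a H\"older length on a non-elementary hyperbolic group $\G$. There is $C>0$ such that, for every subgroup $K\le\G$ and every $0\le s\le1$,
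\[
C^{-1}G_K(s)\le\eta_K(v+s)\le C\,G_K(s).
\]
In particular, $\eta_K(v)=\infty$ if and only if the Schreier graph $K\backslash\G$ is recurrent.
\end{theorem}

The same method locates the critical exponent.

\begin{theorem}\label{thm.2}
In the same setting there is $C>0$ such that, for every subgroup $K\le\G$,
\[
C^{-1}(1-\rho_K)\le v-v_K\le C(1-\rho_K).
\]
\end{theorem}

\begin{remark}
Theorem \ref{thm.2} contains the statement that $v_K=v$ exactly when $K$ is co-amenable. Following work of Brooks \cite{Bro}, Roblin \cite{Rob}, Stadlbauer \cite{Sta} and Dougall and Sharp \cite{DS}, this was proved for hyperbolic groups by Coulon, Dal'Bo and Sambusetti \cite{CDS}, and for a larger class of actions in \cite{CDST}. These last two papers and \cite{Dou} also show that a uniform spectral gap gives a uniform growth gap. The new point is the linear bound in both directions. See \cite{CLWY} for recent work on the set of values taken by $v_K$.
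\end{remark}

Our starting point is an idea of Cantrell \cite[\S3.1]{Can}, which builds on \cite{CF,GMM}. The Cannon coding of $\G$ may have several components of maximal growth. However, any one of them contains the whole group up to bounded error, and so it computes the weighted growth of $\G$, whichever length is used as the weight. In \cite{Can} this gives equality of pressure functions. We use it to pass the symmetry $g\mapsto g^{-1}$ of the group to a single component, which has no visible symmetry of its own. The proof has four steps.
\begin{enumerate}
\item The loops at a vertex of a word maximal component generate a finite index subgroup $H$. We show that every element of $H$ is a loop up to bounded factors \emph{lying in $H$}.
\item We write the weight $e^{-v\psi}$ on loops, up to constants, as the Green function of a random walk on $H$ with an exponential moment.
\item We deduce from the first step that this walk has no drift in the abelianisation of $H$.
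\item Absence of drift bounds the non-symmetric part of the Markov operator by its Dirichlet form, on all Schreier graphs at once. We can then compare the walk with simple random walk.
\end{enumerate}

\begin{remark}
The second step is a form of Lalley's regenerative representation of Gibbs states \cite{Lal}. Connell and Muchnik \cite{CM} realised Gibbs measures as harmonic measures by a different construction. The bound in the fourth step is known as a sector condition. It goes back to Varadhan \cite{Var}, and was used for centred walks on groups by Mathieu \cite{Mat}. Bounding a Green function above by that of a symmetric walk is the method of \cite{BLP}. We prove the versions that we need.
\end{remark}

The rest of this section describes applications. Section \ref{sec.prelim} collects preliminaries, and Section \ref{sec.structure} carries out the first three steps. Theorems \ref{thm.1} and \ref{thm.2} are proved in Section \ref{sec.proofs}, and the applications in Section \ref{sec.app}.

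\subsection{Geodesic flows on covers}
Let $M_0$ be a closed manifold of negative sectional curvature whose geodesic flow has topological entropy $h$. Let $m$ be the equilibrium state of a H\"older potential on $T^1M_0$, and assume that $m$ is invariant under the flip $\xi\mapsto-\xi$. The Liouville and Bowen--Margulis measures are examples. For a cover $M$ of $M_0$, write $\delta(M)$ for the critical exponent of $\pi_1(M)$ and $\lambda_0(M)$ for the bottom of the $L^2$ spectrum of the Laplacian.

\begin{theorem}\label{thm.flow}
Let $M\to M_0$ be a connected cover, not necessarily regular.
\begin{enumerate}
\item If Brownian motion on $M$ is recurrent, then the geodesic flow on $T^1M$ is conservative and ergodic for the lift of $m$. Otherwise it is completely dissipative and not ergodic.
\item There is $C>0$, depending only on $M_0$, such that
\[
C^{-1}\lambda_0(M)\le h-\delta(M)\le C\lambda_0(M).
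\]
\end{enumerate}
\end{theorem}

\subsection{Normal subgroups and orbital counting}
By a theorem of Varopoulos (see \cite{Woe}), the recurrent finitely generated groups are the finite extensions of $\Z^D$ with $D\le2$. Theorem \ref{thm.1} therefore gives the following.

\begin{corollary}
If $K$ is normal in $\G$, then $\eta_K(v)=\infty$ if and only if $\G/K$ is virtually trivial, $\Z$ or $\Z^2$.
\end{corollary}

For quotients of polynomial growth we can also count.

\begin{theorem}\label{thm.count}
Let $\psi$ be a H\"older length on $\G$. Suppose that $K$ is normal and that $\G/K$ has polynomial growth of degree $D$. Then there is $C>0$ such that, for all large $T$,
\[
C^{-1}\frac{e^{vT}}{T^{D/2}}\le\#\{g\in K:\psi(g)\le T\}\le C\frac{e^{vT}}{T^{D/2}}.
\]
\end{theorem}

\begin{remark}
For abelian quotients more precise results are due to Pollicott and Sharp \cite{PS} for manifolds, and to Cantrell and Sharp \cite{CS} for word metrics. Theorem \ref{thm.count} allows any virtually nilpotent quotient, but gives only the order of growth.
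\end{remark}

\section{Preliminaries}\label{sec.prelim}

Throughout, $\G$ is a non-elementary hyperbolic group with identity $o$, and $|g|$ is the word length for a finite symmetric generating set $S$. We write $A\lesssim B$ if $A\le CB$, and $A\asymp B$ if $A\lesssim B\lesssim A$. The constants depend on $\G$, $\psi$ and choices made once and for all. Except in Section \ref{sec.count}, they do not depend on $K$.

\subsection{Cannon's coding and growth tightness}
There is a finite directed graph with edges labelled by $S$, and an initial vertex from which every vertex can be reached, with the following property \cite{GH}: multiplying labels gives a length preserving bijection from the paths starting at the initial vertex onto $\G$. We call it a \emph{Cannon coding}. Every path in it spells a geodesic word, and distinct paths from the same vertex represent distinct elements. We use the same symbol for a path and for the element it represents.

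A strongly connected component is \emph{word maximal} if its number of paths of length $n$ has the same exponential growth rate as the sphere of radius $n$. Such components exist. The first lemma below follows from growth quasi-tightness \cite{AL}; see the proof of \cite[Lemma 4.6]{GMM} and \cite[\S2.7]{Can}.

\begin{lemma}\label{lem.tight}
If $\Cc$ is word maximal, there is a finite set $F\subset\G$ such that every element of $\G$ has the form $f_1yf_2$, with $f_1,f_2\in F$ and $y$ a path in $\Cc$.
\end{lemma}

The second is the extension lemma \cite{AL,Yang}, applied to the action of $N$ on the Cayley graph of $\G$.

\begin{lemma}\label{lem.ext}
Let $N\le\G$ have finite index. There is $C>0$ such that for all $x,y\in N$ there is $a\in N$ with $|a|\le C$ and $|xay|\ge|x|+|y|-C$.
\end{lemma}

\subsection{H\"older lengths}
Let $\Sigma$ be the space of infinite edge paths $\xi=\xi_1\xi_2\cdots$ in a Cannon coding, with shift $\sigma$. A function on $\Sigma$ is H\"older if, for some $\theta\in(0,1)$, it varies by $O(\theta^n)$ on paths sharing their first $n$ edges.

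\begin{definition}\label{def.length}
A function $\psi:\G\to\R$ is a \emph{H\"older length} if, for some $S$, some Cannon coding and some $C>0$:
\begin{enumerate}
\item $|\psi(g^{-1})-\psi(g)|\le C$, $|\psi(gt)-\psi(g)|\le C$ and $\psi(g)\ge|g|/C-C$ for all $g\in\G$ and $t\in S$;
\item $|\psi(gh)-\psi(g)-\psi(h)|\le C$ whenever $|gh|=|g|+|h|$;
\item there is a H\"older function $\Psi:\Sigma\to\R$ such that, for all $\xi$ and $n$,
\[
\Big|\sum_{i=0}^{n-1}\Psi(\sigma^i\xi)-\psi(\xi_1\cdots\xi_n)\Big|\le C.
\]
\end{enumerate}
\end{definition}

A word length is an example, with $\Psi=1$. So is $d(o,\cdot)$ for an invariant strongly hyperbolic metric $d$ that is quasi-isometric to a word metric. Here (2) follows from the Morse lemma, and $\Psi$ is given by the Busemann cocycle \cite[\S2.5]{Can}. This includes Green metrics of finitely supported symmetric admissible walks, and orbit metrics of free convex cocompact actions on $\mathrm{CAT}(-1)$ spaces. Gibbs measures are treated in Section \ref{sec.flow}.

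From now on $\psi$, $S$ and the coding are fixed. By (1), multiplying $g$ on either side by a bounded element changes $\psi(g)$ by a bounded amount. We also fix $C_0\ge1$ with
\begin{equation}\label{eq.qi}
|g|/C_0-C_0\le\psi(g)\le C_0|g|+C_0\qquad(g\in\G).
\end{equation}
In particular $0<v<\infty$.

\begin{lemma}\label{lem.tripod}
Let $g_0,\dots,g_{|g|}$ be the prefixes of a geodesic word for $g$. Then $\psi(g_j)-\psi(g_i)\ge(j-i)/C_0-O(1)$ for $i\le j$. Every $a\in\G$ can be written as $g_jb$, where
\begin{align*}
\psi(a)&=\psi(g_j)+\psi(b)+O(1),\\
\psi(a^{-1}g)&=\psi(g)-\psi(g_j)+\psi(b)+O(1).
\end{align*}
\end{lemma}

\begin{proof}
The first claim follows from (2) and \eqref{eq.qi}. For the second, hyperbolicity gives $j$ such that $g_j$ is within bounded distance of all three sides of a geodesic triangle with vertices $o,a,g$. Apply (1) and (2) to each side.
\end{proof}

\subsection{Schreier graphs}
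Given $K\le\G$, put $X=K\backslash\G$ and $x_0=K\in X$. Let $\pi(g)f(x)=f(xg)$ be the representation of $\G$ on the real space $\ell^2(X)$, and let
\[
\Ec(f)=\frac1{2\#S}\sum_{t\in S}\|\pi(t)f-f\|^2 .
\]
The Markov operator of simple random walk is self-adjoint with a non-negative irreducible kernel. Hence, for $s>0$,
\begin{equation}\label{eq.var}
1-\rho_K=\inf_{f\ne0}\frac{\Ec(f)}{\|f\|^2},\qquad
\frac{G_K(s)}{1+s}=\sup_{f\ne0}\frac{f(x_0)^2}{\Ec(f)+s\|f\|^2}.
\end{equation}
Changing the generating set changes $\Ec$ by a bounded factor, so we may assume that the walk in the introduction uses $S$.

Let $H\le\G$ have finite index and let $\Lambda$ be a finite generating set of $H$. Define a non-negative self-adjoint operator $\Delta_H$ on $\ell^2(X)$, and its resolvent, by
\[
\ip{\Delta_Hf}{f}=\Ec_H(f)=\sum_{h\in\Lambda}\|\pi(h)f-f\|^2,\qquad J_s=(s+\Delta_H)^{-1}.
\]
Then
\begin{equation}\label{eq.dual}
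\ip{J_sf}{f}=\sup_{f'\ne0}\frac{\ip{f}{f'}^2}{\Ec_H(f')+s\|f'\|^2}.
\end{equation}

\begin{lemma}\label{lem.index}
We have $\inf_f\Ec_H(f)/\|f\|^2\asymp1-\rho_K$. For each fixed $R\ge1$,
\[
\ip{J_{s'}\delta_x}{\delta_x}\asymp G_K(s)
\]
whenever $0<s\le1$, $s/R\le s'\le Rs$ and $x=x_0g$ with $|g|\le R$.
\end{lemma}

\begin{proof}
Clearly $\Ec_H\lesssim\Ec$. Neither form increases when $f$ is replaced by $|f|$. Let $U\ni o$ be a set of representatives for $\G/H$. For $f\ge0$ put $\tilde f=\sum_{u\in U}\pi(u)f$, so that $\tilde f\ge f$ and $\|\tilde f\|\asymp\|f\|$. For $t\in S$ write $tu=u'h_{t,u}$, where $h_{t,u}\in H$ and $u\mapsto u'$ permutes $U$. Then
\[
\pi(t)\tilde f-\tilde f=\sum_{u\in U}\pi(u')\big(\pi(h_{t,u})f-f\big),
\]
and so $\Ec(\tilde f)\lesssim\Ec_H(f)$. This proves the first claim. It also shows that $\ip{J_{s'}\delta_x}{\delta_x}$ is comparable to $\sup_f f(x)^2/(\Ec(f)+s\|f\|^2)$. This supremum is at least $1/2$, by taking $f=\delta_x$. Since $|f(x)-f(x_0)|^2\lesssim\Ec(f)$, it changes by a bounded factor when $x$ is replaced by $x_0$. Now use \eqref{eq.var}.
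\end{proof}

\section{Structural results for loops in the coding}\label{sec.structure}

Fix a word maximal component $\Cc$ and a vertex $q$ of $\Cc$. Let $L$ be the set of loops at $q$, including the trivial loop. It embeds in $\G$ as a submonoid on which word length is additive. Let $H$ be the subgroup that it generates. A non-trivial loop is a \emph{first return loop} if it visits $q$ only at its ends. These loops also generate $H$.

\subsection{The subgroup generated by loops}
The first two assertions below are essentially in \cite{GMM,Can}. The third is what lets us control homomorphisms of $H$ that do not extend to $\G$.

\begin{proposition}\label{prop.loops}
There is a finite set $F\subset\G$ with $\G=FLF$. The subgroup $H$ has finite index. There is a finite set $E\subset H$ with $H=ELE$.
\end{proposition}

\begin{proof}
For each vertex $p$ of $\Cc$ fix a path $\kappa_p$ from $q$ to $p$ and a path $\kappa_p'$ from $p$ to $q$. If $y$ is a path from $p$ to $p'$, then $\kappa_py\kappa'_{p'}\in L$. So Lemma \ref{lem.tight} gives $\G=FLF$ for a finite set $F$. Thus finitely many cosets of conjugates of $H$ cover $\G$, and $H$ has finite index by Neumann's lemma \cite{Neu}.

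Let $N\le H$ be a normal subgroup of $\G$ of finite index $k$. For all $x,y\in\G$, every coset of $N$ contains an element $a$ of bounded length with $|xay|\ge|x|+|y|-O(1)$. To see this, fix a transversal and let $r$ represent the given coset. Write $xr=r_1x'$ and $y=y'r_2$, with $x',y'\in N$ and $r_1,r_2$ in the transversal. Then take $a=ra'$, where $a'$ is given by Lemma \ref{lem.ext} for $x',y'$.

Now let $g\in H$. Using this observation $k$ times, we find elements $a_1,\dots,a_k$ of bounded length such that
\[
z=a_1g\,a_2g\cdots a_kg\quad\text{satisfies}\quad|z|\ge k|g|-O(1),
\]
and such that the elements $t_i=a_1g\cdots a_{i-1}g\,a_i$ represent all the cosets of $N$. Write $z=f_1xf_2$ with $x\in L$ and $f_1,f_2\in F$. Choose $i$ for which $t=f_1^{-1}t_i$ lies in $N$. Then $x=tgt'$, where
\[
|t|+|g|+|t'|\le k|g|+O(1)\le|x|+O(1).
\]
By hyperbolicity, the geodesic path $x$ splits as $x_1yx_2$ with $|t^{-1}x_1|$ and $|(tg)^{-1}x_1y|$ bounded. Explicitly, we cut it at the times $\min\{|t|,|x|\}$ and $\min\{|t|+|g|,|x|\}$. If $y$ runs from $p$ to $p'$, then
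\[
g=\big(t^{-1}x_1\kappa_p^{-1}\big)\,\big(\kappa_py\kappa'_{p'}\big)\,\big((\kappa'_{p'})^{-1}(x_1y)^{-1}tg\big).
\]
The middle factor is a loop, and the outer factors have length bounded independently of $g$. The first factor lies in $H$, because $t\in H$ and $x_1\kappa_p^{-1}=(x_1\kappa_p')(\kappa_p\kappa_p')^{-1}$. Hence so does the third.
\end{proof}

\subsection{A centred random walk}
The next result is the main one of this section.

\begin{proposition}\label{prop.walk}
There is a probability measure $\mu$ on $L\setminus\{o\}$, positive on every first return loop, such that:
\begin{enumerate}
\item $w(x):=\sum_{k\ge0}\mu^{*k}(x)\asymp e^{-v\psi(x)}$ for $x\in L$;
\item $\sum_x\mu(x)e^{\epsilon_0|x|}<\infty$ for some $\epsilon_0>0$;
\item $\sum_x\mu(x)\alpha(x)=0$ for every homomorphism $\alpha:H\to\R$.
\end{enumerate}
\end{proposition}

We separate the construction of $\mu$ into two lemmas.

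\begin{lemma}\label{lem.renewal}
There is a function $\mu:L\setminus\{o\}\to[0,\infty)$, positive on first return loops, that satisfies \emph{(1)}.
\end{lemma}

\begin{lemma}\label{lem.tail}
The function constructed in Lemma \ref{lem.renewal} has total mass $1$ and satisfies \emph{(2)}.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop.walk}]
Given the lemmas, only (3) remains. As $H$ has finite index, $|\alpha(x)|\le C_\alpha|x|$ for $x\in H$. Suppose that (3) fails. After changing the sign of $\alpha$, we have $\sum\mu(x)\alpha(x)>0$. By (2) there is then $t>0$ with $\sum\mu(x)e^{-t\alpha(x)}<1$. Summing a geometric series and using (1), we get
\[
\sum_{x\in L}e^{-v\psi(x)-t\alpha(x)}<\infty .
\]
Since $H=ELE$ with $E\subset H$ finite, the same series converges when taken over all of $H$. Replacing $g$ by $g^{-1}$, it also converges over $H$ with $-t$ in place of $t$. As $e^{t\alpha}+e^{-t\alpha}\ge2$, we conclude that $\sum_{g\in H}e^{-v\psi(g)}<\infty$. This contradicts (1), because $\sum_{x\in L}w(x)=\sum_{k\ge0}1=\infty$.
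\end{proof}

\begin{proof}[Proof of Lemma \ref{lem.renewal}]
Put $\Phi=e^{-v\Psi}$ on infinite paths in $\Cc$. For a non-trivial finite path $y$ in $\Cc$, let $\Phi(y)$ be the minimum of $\Phi$ over the infinite paths in $\Cc$ beginning with $y$. There is $\theta\in(0,1)$ such that
\begin{equation}\label{eq.holder}
0\le\log\Phi(\omega)-\log\Phi(y)\lesssim\theta^{|y|}
\end{equation}
whenever the finite or infinite path $\omega$ begins with $y$. For a loop $x$ with edges $x_1,\dots,x_n$ define
\[
w(x)=\prod_{i=1}^n\Phi(x_i\cdots x_n),\qquad w(o)=1 .
\]
By \eqref{eq.holder} and Definition \ref{def.length}(3), $w(x)\asymp e^{-v\psi(x)}$.

Let $\nabla\Phi(y)=\Phi(y)-\Phi(y^-)\ge0$, where $y^-$ is $y$ without its last edge. For a single edge put $\nabla\Phi(y)=\Phi(y)$. Expanding each factor of $w(x)$ gives
\[
w(x)=\sum_{r}\prod_{i=1}^n\nabla\Phi(x_i\cdots x_{r_i}),
\]
where $r=(r_1,\dots,r_n)$ ranges over the sequences with $i\le r_i\le n$. Call $j\in\{1,\dots,n-1\}$ a \emph{cut} of $r$ if $x_1\cdots x_j$ is a loop and $r_i\le j$ for all $i\le j$. Define $\mu(x)$ to be the sum of the terms with no cut. For a first return loop, $\mu(x)=w(x)>0$.

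Splitting a term at all of its cuts writes it, in a unique way, as a product of terms without cuts. Conversely, every such product arises. Therefore $w(x)$ is the sum of $\mu(c_1)\cdots\mu(c_k)$ over all factorisations $x=c_1\cdots c_k$ into non-trivial loops. That is, $w=\sum_k\mu^{*k}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem.tail}]
Let $Z_n$ and $\mu_n$ be the sums of $w$ and $\mu$ over loops of length $n$, and put $Z(z)=\sum Z_nz^n$. Since $\G=FLF$, the series $\sum_{x\in L}e^{-t\psi(x)}$ has abscissa of convergence $v$. By \eqref{eq.qi}, the radius of convergence of $Z$ is therefore exactly $1$.

We next continue $Z$ meromorphically. Let $\Omega$ consist of the infinite paths in $\Cc$ and the finite paths in $\Cc$ ending at $q$, including the trivial path $\varnothing$ at $q$. Give two distinct paths distance $\theta^n$ if they share exactly $n$ initial edges. Then $\Omega$ is compact, and $\log\Phi$ is Lipschitz on $\Omega\setminus\{\varnothing\}$ by \eqref{eq.holder}. Define a transfer operator on Lipschitz functions by
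\[
\Lc f(\omega)=\sum_e\Phi(e\omega)f(e\omega),
\]
where $e$ ranges over the edges of $\Cc$ that end at the initial vertex of $\omega$. If $\chi$ is the indicator of the paths starting at $q$, then $Z_n=\Lc^n\chi(\varnothing)$.

Every path in $\Cc$ extends to a loop at $q$ by adding boundedly many edges, and this changes its weight by a bounded factor. Hence $\limsup\|\Lc^n1\|_\infty^{1/n}\le1$. The usual distortion estimate gives
\[
\mathrm{Lip}(\Lc^nf)\lesssim\|\Lc^n1\|_\infty\big(\theta^n\,\mathrm{Lip}(f)+\|f\|_\infty\big).
\]
By Hennion's theorem \cite{Hen}, the essential spectral radius of $\Lc$ is at most $\theta$. So $Z(z)=(I-z\Lc)^{-1}\chi(\varnothing)$ is meromorphic on $|z|<1/\theta$.

Pringsheim's theorem says that a power series with non-negative coefficients is singular at its radius of convergence. Thus $Z$ has a pole at $1$. On the unit disc we have $\sum\mu_nz^n=1-1/Z(z)$, and the right hand side is holomorphic at $1$ with value $1$. By Pringsheim's theorem again, $\sum\mu_nz^n$ has radius of convergence greater than $1$, and $\sum\mu_n=1$.
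\end{proof}

\section{Proofs of the main theorems}\label{sec.proofs}

Choose a finite set $\Lambda$ of first return loops that generates $H$, and use it to define $\Ec_H$ and $J_s$. The word length $|\cdot|_\Lambda$ on $H$ is comparable to $|\cdot|$. Fix $K\le\G$ and define
\[
P_s=\sum_x\mu(x)e^{-s|x|}\pi(x),\qquad R_s=\sum_{k\ge0}P_s^k=\sum_{x\in L}w(x)e^{-s|x|}\pi(x),
\]
and
\[
W_s=\sum_{g\in\G}e^{-(v+s)\psi(g)}\pi(g).
\]
For real $s$ these are kernels on $X\times X$ with entries in $[0,\infty]$, and $W_s(x_0,x_0)=\eta_K(v+s)$. For $s>0$ they are bounded operators, and $R_s=(I-P_s)^{-1}$. Propositions \ref{prop.loops} and \ref{prop.walk} and \eqref{eq.qi} give the following inequalities between entries, for $0<s\le1$:
\begin{gather}
R_{C_0s}\lesssim W_s\lesssim\sum_{f_1,f_2\in F}\pi(f_1)R_{s/C_0}\pi(f_2),\label{eq.sand}\\
W_{-s}\lesssim\sum_{f_1,f_2\in F}\pi(f_1)R_{-C_0s}\pi(f_2).\label{eq.sandneg}
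\end{gather}

We first turn the absence of drift into a sector condition.

\begin{lemma}\label{lem.sector}
For all $f,f'\in\ell^2(X)$,
\[
|\ip{(I-P_0)f}{f'}|\lesssim\Ec_H(f)^{1/2}\Ec_H(f')^{1/2}.
\]
\end{lemma}

\begin{proof}
Write $\Theta$ for the right hand side, and put $\gamma(h)=\ip{\pi(h)f-f}{f'}$ for $h\in H$. By the triangle inequality, $\|\pi(h)f-f\|\le|h|_\Lambda\Ec_H(f)^{1/2}$. Therefore
\[
|\gamma(hh')-\gamma(h)-\gamma(h')|=|\ip{\pi(h')f-f}{\pi(h^{-1})f'-f'}|\le|h|_\Lambda|h'|_\Lambda\Theta .
\]
In particular $|\gamma(h)+\gamma(h^{-1})|\le\Theta$ for $h\in\Lambda$. Let $\mathbf y=(\gamma(h))_{h\in\Lambda}\in\R^\Lambda$. For a word $u$ of length $n$ in $\Lambda^{\pm1}$, let $\mathbf e(u)\in\Z^\Lambda$ be its vector of exponent sums. Induction on $n$ gives
\begin{equation}\label{eq.word}
|\gamma(u)-\mathbf e(u)\cdot\mathbf y|\le n^2\Theta .
\end{equation}
Represent each $x\in L$ by a word $u_x$ of length $O(|x|)$, and put $\mathbf b=\sum\mu(x)\mathbf e(u_x)$. Since $\mu$ has a finite second moment,
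\[
\ip{(P_0-I)f}{f'}=\sum_x\mu(x)\gamma(x)=\mathbf b\cdot\mathbf y+O(\Theta).
\]

A vector in $\R^\Lambda$ extends to a homomorphism $H\to\R$ exactly when it is orthogonal to $\mathbf e(r)$ for every word $r$ representing the identity. By Proposition \ref{prop.walk}(3), $\mathbf b$ is orthogonal to all these vectors. Hence $\mathbf b$ is a finite linear combination of vectors $\mathbf e(r_1),\dots,\mathbf e(r_l)$, where each $r_i$ represents the identity. This combination does not depend on $K$, $f$ or $f'$. As $\gamma(r_i)=0$, \eqref{eq.word} gives $|\mathbf b\cdot\mathbf y|\lesssim\Theta$.
\end{proof}

\begin{proposition}\label{prop.resolvent}
For $0<s\le C_0$ and $f,f'\in\ell^2(X)$,
\[
\ip{R_sf}{f}\gtrsim\ip{J_sf}{f},\qquad|\ip{R_sf}{f'}|\lesssim\ip{J_sf}{f}^{1/2}\ip{J_sf'}{f'}^{1/2}.
\]
\end{proposition}

\begin{proof}
Put $Q(f)=\Ec_H(f)+s\|f\|^2$. We have
\begin{equation}\label{eq.energy}
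\begin{split}
\ip{(I-P_s)f}{f}={}&\sum_x\mu(x)(1-e^{-s|x|})\|f\|^2\\
&+\frac12\sum_x\mu(x)e^{-s|x|}\|\pi(x)f-f\|^2 .
\end{split}
\end{equation}
Since $\mu$ is positive on $\Lambda$, this is $\gtrsim Q(f)$. On the other hand $\|P_s-P_0\|\lesssim s$, so Lemma \ref{lem.sector} gives
\[
|\ip{(I-P_s)f}{f'}|\lesssim Q(f)^{1/2}Q(f')^{1/2}.
\]

Let $u=R_sf$. By the first of these bounds and \eqref{eq.dual},
\[
Q(u)\lesssim\ip{f}{u}\le\ip{J_sf}{f}^{1/2}Q(u)^{1/2}.
\]
Thus $Q(u)\lesssim\ip{J_sf}{f}$, and the upper bound follows from $|\ip{u}{f'}|\le Q(u)^{1/2}\ip{J_sf'}{f'}^{1/2}$. By the second bound,
\[
|\ip{f}{f'}|=|\ip{(I-P_s)u}{f'}|\lesssim Q(u)^{1/2}Q(f')^{1/2}
\]
for all $f'$. So \eqref{eq.dual} gives $\ip{J_sf}{f}\lesssim Q(u)\lesssim\ip{f}{u}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.1}]
Let $0<s\le1$. By \eqref{eq.sand}, Proposition \ref{prop.resolvent} and Lemma \ref{lem.index},
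\[
\eta_K(v+s)\gtrsim\ip{R_{C_0s}\delta_{x_0}}{\delta_{x_0}}\gtrsim\ip{J_{C_0s}\delta_{x_0}}{\delta_{x_0}}\asymp G_K(s).
\]
The same three results give
\[
\eta_K(v+s)\lesssim\sum_{f_1,f_2\in F}\ip{R_{s/C_0}\delta_{x_0f_2^{-1}}}{\delta_{x_0f_1}}\lesssim G_K(s).
\]
Letting $s\to0$ gives the case $s=0$. Finally, $G_K(0)=\infty$ means precisely that the Schreier graph is recurrent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.2}]
Write $\lambda=1-\rho_K\le1$. For the lower bound we may assume that $\lambda>0$. For $0<s\le\epsilon_0/2$ we have $\|P_{-s}-P_0\|\lesssim s$. By \eqref{eq.energy} for $P_0$ and Lemma \ref{lem.index}, there are $c,C>0$ with
\[
\ip{P_{-s}f}{f}\le(1-c\lambda+Cs)\|f\|^2 .
\]
Take $s=c'\lambda$ for a small constant $c'$, so that the bracket is less than $1$. As the kernel of $P_{-s}$ is non-negative, $|\ip{P_{-s}f}{f}|\le\ip{P_{-s}|f|}{|f|}$ for complex $f$. So the numerical radius of $P_{-s}$, and hence its spectral radius, is less than $1$. All entries of $R_{-s}$ are then finite. By \eqref{eq.sandneg}, $\eta_K(v-s/C_0)<\infty$. Thus $v-v_K\gtrsim\lambda$.

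For the upper bound we may assume that $v_K<v$. Put $\epsilon=(v-v_K)/2$ and $t=v-\epsilon\ge v/2$. For $g\in\G$, Lemma \ref{lem.tripod} gives
\begin{align*}
\sum_{a\in\G}e^{-v\psi(a)-t\psi(a^{-1}g)}
&\lesssim e^{-t\psi(g)}\sum_{j=0}^{|g|}e^{-\epsilon\psi(g_j)}\sum_{b\in\G}e^{-(v+t)\psi(b)}\\
&\lesssim\epsilon^{-1}e^{-t\psi(g)},
\end{align*}
where we used \eqref{eq.qi} and $v+t\ge3v/2$. Define
\[
u(x)=\sum_{g:\,xg=x_0}e^{-t\psi(g)}\qquad(x\in X).
\]
This is a sum over a coset of $K$, so it is positive, and it is finite because $t>v_K$. The estimate above shows that $W_0u\lesssim\epsilon^{-1}u$. Moreover $W_0(x,y)\asymp W_0(y,x)$. For $f\ge0$, the Schur test now gives
\begin{align*}
\ip{W_0f}{f}&\le\frac12\sum_{x,y}W_0(x,y)\Big(f(x)^2\frac{u(y)}{u(x)}+f(y)^2\frac{u(x)}{u(y)}\Big)\\
&\lesssim\epsilon^{-1}\|f\|^2 .
\end{align*}
For $0<s\le1$ we have $R_s\lesssim W_0$ entry by entry. By \eqref{eq.dual} and Proposition \ref{prop.resolvent}, for non-zero $f\ge0$,
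\[
\frac{\|f\|^4}{\Ec_H(f)+s\|f\|^2}\le\ip{J_sf}{f}\lesssim\ip{R_sf}{f}\lesssim\epsilon^{-1}\|f\|^2 .
\]
Letting $s\to0$ gives $\Ec_H(f)\gtrsim\epsilon\|f\|^2$. Lemma \ref{lem.index} then gives $\lambda\gtrsim v-v_K$.
\end{proof}

\section{Applications: proofs}\label{sec.app}

\subsection{Geodesic flows on covers}\label{sec.flow}
Write $M_0=\G\backslash\widetilde M$ and $M=K\backslash\widetilde M$, and fix $p\in\widetilde M$. Let $m$ be the equilibrium state of the H\"older potential $\varphi$, normalised to have pressure zero. Put
\[
\psi(g)=-\int_p^{gp}\varphi ,
\]
where the lift of $\varphi$ is integrated along the geodesic segment.

\begin{lemma}\label{lem.gibbs}
If $m$ is flip-invariant, then $\psi$ is a H\"older length and $v=1$.
\end{lemma}

\begin{proof}
We use standard facts from \cite[Chapters 3 and 6]{PPS}. Moving the endpoints of a segment by a bounded amount changes the integral by a bounded amount. With the Morse lemma, this gives the second inequality of Definition \ref{def.length}(1), and also (2). The potential $\varphi$ and its composition with the flip have the same equilibrium state and pressure. They are therefore cohomologous, and $\psi(g^{-1})=\psi(g)+O(1)$.

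The unique equilibrium state has positive entropy. So the variational principle gives $\int\varphi\,d\nu<0$ for every invariant probability measure $\nu$. By compactness, $\psi(g)\ge|g|/C-C$ for some $C$. For (3), take
\[
\Psi(\xi)=\lim_{n\to\infty}\big(\psi(\xi_1\cdots\xi_n)-\psi(\xi_2\cdots\xi_n)\big).
\]
Up to sign, this is the Gibbs cocycle of $\varphi$ for the points $p$ and $\xi_1p$, evaluated at the boundary point defined by $\xi$. It is H\"older in that point, and hence in $\xi$. Its Birkhoff sums telescope, so (3) follows from (2). Finally, the abscissa of convergence of $\sum_ge^{-\psi(g)-sd(p,gp)}$ is the pressure, which is zero. Thus $v=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.flow}]
The lift of $m$ to $T^1M$ is the Gibbs measure built from the Patterson densities of $\G$, regarded as densities for $K$. For non-elementary $K$ we apply the Hopf--Tsuji--Sullivan--Roblin dichotomy \cite[Theorem 5.4]{PPS}. It says that the flow is conservative and ergodic if $\eta_K(1)=\infty$, and is completely dissipative and not ergodic otherwise. If $K$ is trivial or cyclic, then $\eta_K(1)<\infty$ and almost every geodesic leaves every compact set, so the same statement holds.

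By Lemma \ref{lem.gibbs} and Theorem \ref{thm.1}, $\eta_K(1)=\infty$ exactly when $K\backslash\G$ is recurrent. This graph is roughly isometric to $M$, and both have bounded geometry. By Kanai's theorem \cite{Kan}, one is recurrent if and only if the other is. This proves (1).

For (2), apply Theorem \ref{thm.2} to $\psi(g)=d(p,gp)$. This is a H\"older length, being a multiple of the one defined by $\varphi=-h$. We obtain $h-\delta(M)\asymp1-\rho_K$. It remains to recall the standard comparison $\lambda_0(M)\asymp1-\rho_K$, and to note that it is uniform in $K$.

A fixed $\G$-equivariant smooth partition of unity on $\widetilde M$ turns $f\ge0$ on $X$ into a function on $M$ with comparable $L^2$ norm and with energy $\lesssim\Ec(f)$. Hence $\lambda_0(M)\lesssim1-\rho_K$. Conversely, given a test function $u$ on $M$, let $f(Kg)$ be the mean of its lift over the $g$-translate of a fixed large ball. The Poincar\'e inequality on a fixed larger ball gives
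\[
\Ec(f)\lesssim\|\nabla u\|^2,\qquad\|u\|^2\lesssim\|f\|^2+\|\nabla u\|^2 .
\]
So $1-\rho_K\lesssim\lambda_0(M)$ when $\lambda_0(M)$ is below a fixed constant, and the inequality is trivial otherwise.
\end{proof}

\subsection{Orbital counting}\label{sec.count}
Let $K$ be as in Theorem \ref{thm.count}; constants may now depend on $K$. After a bounded change of $\psi$, we may assume that $\psi(g)=\psi(g^{-1})\ge0$ and $\psi(o)=0$. Fix an even integer $k>D/2$. Put
\[
N_K(T)=\#\{g\in K:\psi(g)\le T\},\qquad A(T)=e^{-vT}N_K(T),
\]
and for a function $Y$ on $[0,\infty)$ write
\[
\widehat Y(s)=\int_0^\infty(1+T)^{k-1}e^{-sT}Y(T)\,dT .
\]
We first count on average.

\begin{lemma}\label{lem.laplace}
For $0<s\le1$ we have $\widehat A(s)\asymp s^{D/2-k}$.
\end{lemma}

\begin{proof}
As $K$ is normal, $\tau(V)=\ip{V\delta_{x_0}}{\delta_{x_0}}$ is a trace on the von Neumann algebra generated by $\pi(\G)$. Let $\|V\|_k=\tau((V^*V)^{k/2})^{1/k}$ be the associated norm. By Proposition \ref{prop.resolvent}, $R_s=J_s^{1/2}U_sJ_s^{1/2}$ with $\|U_s\|\lesssim1$, and $J_s\lesssim R_s+R_s^*$ as quadratic forms. H\"older's inequality and the monotonicity of $\|\cdot\|_k$ on positive operators give $\|R_s\|_k\asymp\|J_s\|_k$.

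The quantity $\tau(e^{-t\Delta_H})$ is the return probability of a symmetric finitely supported continuous time walk that generates $HK/K$. This group has polynomial growth of degree $D$, so $\tau(e^{-t\Delta_H})\asymp(1+t)^{-D/2}$ by Varopoulos' estimate (see \cite{Woe}). Hence, for $0<s\le C_0$,
\[
\|J_s\|_k^k=\frac1{(k-1)!}\int_0^\infty t^{k-1}e^{-st}\tau(e^{-t\Delta_H})\,dt\asymp s^{D/2-k}.
\]
Since $k$ is even, $\|\cdot\|_k$ is an increasing function of the entries of a non-negative kernel. The operator $W_s$ is self-adjoint, so \eqref{eq.sand} gives $\tau(W_s^k)\asymp s^{D/2-k}$.

To evaluate this trace, let $\omega_s=e^{-(v+s)\psi}$. We claim that, for each fixed $l\ge1$,
\[
\omega_s^{*l}(g)\asymp(1+|g|)^{l-1}\omega_s(g)
\]
uniformly in $g$ and $0<s\le1$. In the notation of Lemma \ref{lem.tripod}, $\omega_s(a)\omega_s(a^{-1}g)\asymp\omega_s(g)\omega_s(b)^2$. If the claim holds for $l$, then
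\begin{align*}
\omega_s^{*(l+1)}(g)&\lesssim\omega_s(g)\sum_{j=0}^{|g|}\sum_{b\in\G}(1+j+|b|)^{l-1}e^{-2v\psi(b)}\\
&\lesssim(1+|g|)^l\omega_s(g).
\end{align*}
The terms $a=g_j$ of the convolution give the matching lower bound. This proves the claim, and therefore
\[
\tau(W_s^k)=\sum_{g\in K}\omega_s^{*k}(g)\asymp\sum_{g\in K}\int_{\psi(g)}^\infty(1+T)^{k-1}e^{-(v+s)T}\,dT=\widehat A(s).\qedhere
\]
\end{proof}

To remove the averaging, we compare $A$ with a function that is almost decreasing. Put
\[
\beta_T=e^{-vT}\sum_{\psi(g)\le T}\pi(g),\qquad B(T)=\|\beta_T\delta_{x_0}\|^2 .
\]

\begin{lemma}\label{lem.mono}
There is $C_2>0$ such that, for all $T,T'\ge0$,
\begin{gather*}
B(T+T')\lesssim B(T),\qquad A(2T)\lesssim B(T),\\
B(T)\lesssim\int_0^{2T+C_2}e^{-v(2T-t)/2}A(t)\,dt .
\end{gather*}
\end{lemma}

\begin{proof}
The $\mu$-random walk from $o$ visits $x\in L$ with probability $w(x)$. Its positions lie in order along a geodesic. By Lemma \ref{lem.tripod}, boundedly many of them have $\psi\in[T,T+1]$. So $\sum w(x)\lesssim1$, the sum being over the loops with $\psi(x)\in[T,T+1]$. Since $\G=FLF$, it follows that $N_\G(T)\lesssim e^{vT}$. In particular $\|\beta_T\|\lesssim1$.

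Suppose that $\psi(g)\le T+T'$. Split a geodesic word for $g$ at its longest suffix with $\psi\le T$. The remaining prefix has $\psi\le T'+C_1$ for a constant $C_1\ge0$. Hence $\beta_{T+T'}\lesssim\beta_{T'+C_1}\beta_T$ entry by entry. This gives the first inequality. It also gives
\[
A(2T)=\tau(\beta_{2T})\lesssim B(T+C_1)^{1/2}B(T)^{1/2}\lesssim B(T).
\]

For the third inequality, write $B(T)=e^{-2vT}\sum_{g\in K}n(g)$, where $n(g)$ counts the $a\in\G$ with $\psi(a)\le T$ and $\psi(a^{-1}g)\le T$. By Lemma \ref{lem.tripod}, any such $a$ equals $g_jb$ with
\[
\psi(b)\le T-\psi(g)/2-|\psi(g_j)-\psi(g)/2|+O(1).
\]
So $n(g)=0$ unless $\psi(g)\le2T+O(1)$, and
\[
n(g)\lesssim e^{v(T-\psi(g)/2)}\sum_je^{-v|\psi(g_j)-\psi(g)/2|}\lesssim e^{v(T-\psi(g)/2)}.
\]
Now use $e^{-v\psi(g)/2}\lesssim\int_{\psi(g)}^{\psi(g)+1}e^{-vt/2}\,dt$ and sum over $g\in K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.count}]
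The last two inequalities of Lemma \ref{lem.mono} give $\widehat A(s/2)\asymp\widehat B(s)$ for $0<s\le1$. By Lemma \ref{lem.laplace}, $\widehat B(s)\asymp s^{D/2-k}$. As $B$ is almost decreasing, for $T\ge1$ we have
\[
T^kB(T)\lesssim\widehat B(1/T)\lesssim T^{k-D/2}.
\]
Thus $B(T)\lesssim(1+T)^{-D/2}$ for all $T\ge0$, and the same bound holds for $A$.

For $l\ge1$ and $T\ge1$, splitting the integral at $T$ gives
\[
(lT)^{k-D/2}\lesssim\widehat B\big(1/(lT)\big)\lesssim T^{k-D/2}+(lT)^kB(T),
\]
with constants independent of $l$. Since $k>D/2$, fixing $l$ large shows that $B(T)\gtrsim T^{-D/2}$.

Finally, split the integral in Lemma \ref{lem.mono} at $2T-l'$. By the upper bound for $A$, the first part is $O(e^{-vl'/4}T^{-D/2})$. As $N_K$ is increasing, the second part is at most a constant, depending on $l'$, times $A(2T+C_2)$. Fixing $l'$ large gives $A(2T+C_2)\gtrsim T^{-D/2}$ for all large $T$, which completes the proof.
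\end{proof}

\end{document}
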